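# Tamagawa numbers divide Heegner points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jetchev proved that Kolyvagin's derived Heegner points are divisible by the $p$-part of each Tamagawa number. The refined Kolyvagin conjecture predicts that their exact common divisor is the $p$-part of the product of all Tamagawa numbers. We prove divisibility by the product in every rank, for abelian varieties with real multiplication over any totally real field, with no hypothesis on the reduction or the splitting at $p$. We then prove the conjectured equality for elliptic curves over $\mathbb Q$ at every good ordinary prime $p\ge5$ with surjective mod $p$ representation that is unramified in the imaginary quadratic field. The inert case was open.

## 1. Introduction

Let $E/\mathbb Q$ be an elliptic curve of conductor $N$ with Tamagawa numbers $c_q$. Let $K$ be an imaginary quadratic field of discriminant $D_K\ne-3,-4$ in which all primes dividing $N$ split. Let $p$ be an odd prime such that $\bar\rho:G_{\mathbb Q}\to\operatorname{Aut}E[p]$ is surjective. Fix a parametrization $X_0(N)\to E$ with Manin constant prime to $p$.

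Let $p^{m_0}$ be the largest power of $p$ dividing the Heegner point $y_K$, and let $p^{m_\infty}$ be the largest power dividing all derived Heegner points (see §2.2). If $y_K$ has infinite order, Kolyvagin [Ko] proved that $\#\text{Ш}(E/K)[p^\infty]=p^{2(m_0-m_\infty)}$. The Birch and Swinnerton-Dyer formula therefore leads to the following statement, formulated by Jetchev [J] in rank one and by W. Zhang [Z2, Conj. 4.5] in every rank.

**Refined Kolyvagin conjecture.** $\;m_\infty=\sum_{q\mid N}\operatorname{ord}_p c_q$.

It contains Kolyvagin's conjecture $m_\infty<\infty$, under which Heegner points determine the Selmer corank in every rank.

### Previous results

- Jetchev [J] proved $m_\infty\ge\max_q\operatorname{ord}_pc_q$ for $p\nmid N$.
- W. Zhang [Z1] proved the conjecture for good ordinary $p\ge5$, under ramification hypotheses that make both sides zero.
- Burungale, Castella, Grossi and Skinner proved the following.

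> **Split case** ([BCGS, Thm. B]; see also [CS, Thm. C]). The conjecture holds if $p\ge5$ is good ordinary, $p$ splits in $K$, and $D_K$ is odd.

- For inert ordinary $p$, Castella and Sano [CS, Thm. C] showed that the conjecture is equivalent to the Heegner point main conjecture, and left both open. Sweeting [Sw] proved $m_\infty<\infty$ there when some prime divides $N$ exactly once.
- Good non-ordinary primes are studied through signed main conjectures in [Ki, LZ].
- OpenAI [OA] has announced the Birch and Swinnerton-Dyer formula for elliptic curves over $\mathbb Q$ of Selmer corank at most one. This gives the conjecture when $y_K$ has infinite order. We do not use it.

### New results

Let $K/F$ be a CM extension of a totally real field. Let $A/F$ be an abelian variety with real multiplication, and $\mathfrak p$ a prime of odd residue characteristic in its coefficient field. Let $\Phi_v$ be the $\mathfrak p$-part of the Néron component group at $v$, and put
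$$t=\sum_{v\text{ of }F\text{ split in }K}\operatorname{length}\Phi_v(\mathbb F_v).$$
A *Heegner system* is a family of points satisfying the usual norm and congruence relations (§2.1). CM points on modular and Shimura curves give Heegner systems.

**Theorem A.** *Assume that $G_K$ acts absolutely irreducibly on $A[\mathfrak p]$ with $-1$ in its image, and that $K$ satisfies the unit condition* (U) *of §2.1. Then every Heegner system on $A$ satisfies*
$$m_\infty\ge t.$$
*If $y_K$ has infinite order, then*
$$\operatorname{length}\text{Ш}(A/K)[\mathfrak p^\infty]+2t\le 2m_0 .$$

In particular, the inequality $\ge$ in the refined Kolyvagin conjecture always holds. This includes $p=3$, primes of supersingular, multiplicative or additive reduction, and primes inert or ramified in $K$.

**Theorem B.** *The refined Kolyvagin conjecture holds whenever $p\ge5$ is a prime of good ordinary reduction that is unramified in $K$.*

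Kolyvagin's conjecture follows at these primes, with no condition on $N$. By [CS, Thm. C], so does the Heegner point main conjecture in the form stated there, when $D_K$ is odd.

We deduce Theorem B from the split case by two reductions, which are also valid at supersingular primes.

**Theorem C.** *Let $p\ge5$ and $p\nmid N$.*

1. *The conjecture holds for $(E,K)$ if and only if a newform of minimal level congruent to $E$ has $m_\infty=0$ over $K$.*
2. *Suppose $p\nmid D_K$. Let $K_1$ be an imaginary quadratic field of odd discriminant $\ne-3$ in which all primes dividing $pND_K$ split. If the conjecture holds over $K_1$ for $E$ and for its twist $E^K$, then it holds for $(E,K)$.*

We do not prove the inequality $m_\infty\le t$ at non-ordinary or bad primes, or for $F\neq\mathbb Q$.

### Method and credit

We deform the Heegner system along tamely ramified ring class $p$-extensions in which the split bad primes are inert. In the limit, the Selmer group becomes a self-orthogonal lattice over a power series ring. At the trivial character this lattice has colength exactly $2t$ in the classical one. Kolyvagin's argument shows that the square of the deformed class is an integral multiple of an adjugate matrix, and specializing gives Theorem A. For Theorem B we compare four quadratic twists by the Gross–Zagier formula. Two equalities over $K_1$ then force two inequalities over $K$ to be equalities.

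Tame ring class deformations appear in OpenAI's work on the $p$-converse theorem (see [BT]). Ultraprimes come from [Sw]. Section 4 adapts arguments of Kolyvagin and Howard [H], and the descent is modelled on [BCGS, CS]. Section 6 follows the pattern of Greenberg–Vatsal [GV]. Lowering Selmer ranks by level raising follows [Z1].

## 2. Heegner systems

### 2.1. Setting

Let $\mathfrak O$ be the ring of integers of a totally real field of degree $\dim A$, acting on $A$ over $F$. Let $\mathfrak p\mid p$ with $p$ odd. Write $\mathcal O$ for the completion at $\mathfrak p$, $\varpi\in\mathfrak O$ for a uniformizer, and $\mathbb F$ for the residue field. Groups of points are localized at $\mathfrak p$. Put $T=T_{\mathfrak p}A$ and $\bar T=T/\varpi T$, and fix a complex conjugation $c\in G_F$. We assume:

- **(H)** $\bar T$ is absolutely irreducible over $K$, and some $g_0\in G_K$ acts on it as $-1$.
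- **(U)** $K^\times\cap\hat F^\times\hat{\mathcal O}_K^\times=F^\times$.

For $F=\mathbb Q$, condition (U) says $D_K\ne-3,-4$. In general it holds if $\pm1$ are the only roots of unity in $K$ and $K/F$ is ramified at an odd prime.

A suitably scaled polarization gives a perfect alternating pairing $T\times T\to\mathcal O(1)$. The local Kummer images are their own annihilators for this pairing. We write $\doteq$ for equality up to a unit. For $z$ in a free module over a discrete valuation ring, $\operatorname{ord}z$ is the exponent of the largest power of the uniformizer dividing $z$.

Let $S$ be a finite set of primes of $F$ containing those above $p$, those ramified in $K$, and those of bad reduction. Let $\Sigma$ be the set of primes of $K$ above the primes of $S$ that split in $K$. If $L_w/K_v$ is finite and unramified, then by [Mi, I.3.8]
$$H^1(K_v^{\rm ur}/L_w,A^0)=0,\qquad H^1(K_v^{\rm ur}/L_w,A)=H^1(\mathbb F_w,\Phi_v).\tag{2.1}$$
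Note that $\sum_{v\in\Sigma}\operatorname{length}H^1(\mathbb F_v,\Phi_v)=2t$.

For a squarefree ideal $\mathfrak a$ of $F$ prime to $S$, let $K[\mathfrak a]$ be the ring class field with group $\hat K^\times/K^\times\hat F^\times\hat{\mathcal O}_{\mathfrak a}^\times$. By (U),
$$\operatorname{Gal}(K[\mathfrak a]/K[1])=\prod_{\ell\mid\mathfrak a}G_\ell,\qquad G_\ell=(\mathcal O_K/\ell)^\times/(\mathcal O_F/\ell)^\times .$$
Let $a_\ell$ be the trace of $\mathrm{Fr}_\ell$ on $T$. A **Heegner system** is a family of points $y_{\mathfrak a}\in A(K[\mathfrak a])$ such that, for primes $\ell\notin S$ with $\ell\nmid\mathfrak a$:

- The trace of $y_{\mathfrak a\ell}$ to $K[\mathfrak a]$ is $a_\ell y_{\mathfrak a}$ if $\ell$ is inert, and $(a_\ell-\mathrm{Fr}_\lambda-\mathrm{Fr}_{\bar\lambda})y_{\mathfrak a}$ if $\ell=\lambda\bar\lambda$ splits.
- If $\ell$ is inert, then $y_{\mathfrak a\ell}\equiv\mathrm{Fr}_\ell\,y_{\mathfrak a}$ modulo every prime above $\ell$.

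For these relations on modular and Shimura curves, see [Gr, §3], [N, §4] and the appendix of [CV]. Put $y_K=\operatorname{Tr}_{K[1]/K}y_1$ and $m_0=\operatorname{ord}y_K$, computed in $A(K)\otimes_{\mathfrak O}\mathcal O$.

We use Poitou–Tate duality in two standard forms.

- **(PT1)** Impose self-dual local conditions outside a finite set $\mathcal N$ of primes. The image of the resulting group in $\bigoplus_{v\in\mathcal N}H^1(K_v,\cdot)$ is its own annihilator.
- **(PT2)** Suppose $\mathcal F\subset\mathcal G$ are Selmer structures and the dual Selmer group of $\mathcal F$ vanishes. Then $\mathrm{Sel}_{\mathcal G}/\mathrm{Sel}_{\mathcal F}\cong\bigoplus_v\mathcal G_v/\mathcal F_v$.

### 2.2. Kolyvagin classes

A *Kolyvagin prime* is an inert prime $\ell\notin S$ with
$$M(\ell):=\min(\operatorname{ord}(N\ell+1),\operatorname{ord}a_\ell)\ge1.$$
For a squarefree product $n$ of such primes, put $M(n)=\min_{\ell\mid n}M(\ell)$. Fix generators $\sigma_\ell$ of $G_\ell$, and put $D_\ell=\sum_{j=0}^{N\ell}j\sigma_\ell^j$ and $D_n=\prod_{\ell\mid n} D_\ell$.

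The prime $\lambda$ above $\ell$ splits completely in $K[\mathfrak a]$ if $\ell\nmid\mathfrak a$. For $k\le M(\ell)$, the group $G_{K_\lambda}$ acts trivially on $A[\mathfrak p^k]$, and
$$H^1(K_\lambda,A[\mathfrak p^k])=H_f\oplus H_{tr}.$$
Here $H_f$ is the unramified part, and the *transverse* part $H_{tr}$ consists of the classes split by $K[\ell]$. Both are Lagrangian. Evaluation at $\mathrm{Fr}_\lambda$, respectively $\sigma_\ell$, identifies each with $A[\mathfrak p^k]$. Define an isomorphism $\phi_\ell:H_f\to H_{tr}$ by $(\phi_\ell x)(\sigma_\ell)=\mathrm{Fr}_\ell\,x(\mathrm{Fr}_\lambda)$. It anticommutes with $c$.

Let $\mathfrak r$ be $1$ or a split prime outside $S$. Let $k\le M(n)$ and $P=D_ny_{\mathfrak rn}$. We have $(\sigma_\ell-1)D_\ell=N\ell+1-\operatorname{Tr}_{G_\ell}$. Hence for $g\in G_{K[\mathfrak r]}$, the point $(g-1)P$ is $\varpi^k$ times a combination of conjugates of the points $y_{\mathfrak rm}$ with $m\mid n$. By (H), $A$ has no $\mathfrak p$-torsion over ring class fields. So
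$$g\longmapsto(g-1)\frac P{\varpi^k}-\frac{(g-1)P}{\varpi^k}\tag{2.2}$$
defines a class in $H^1(K[\mathfrak r],A[\mathfrak p^k])$. It is the unique class restricting to the Kummer class of $P$.

Let $\kappa^{\mathfrak r}_{n,k}(L)$ be its corestriction to a field $K\subset L\subset K[\mathfrak r]$, and put $\kappa_{n,k}=\kappa^1_{n,k}(K)$. The class $\kappa_{n,k}$ vanishes exactly when Kolyvagin's derived point of conductor $n$ is divisible by $\varpi^k$. Thus
$$m_\infty=\inf\{k-1:\ \kappa_{n,k}\ne0\text{ for some }n\text{ with }M(n)\ge k\}.$$

These classes have the following standard properties.

- **(K1)** $\kappa^{\mathfrak r}_{n,k}(K)=(a_{\mathfrak r}-2)\kappa_{n,k}$ for $\mathfrak r\neq1$.
- **(K2)** At $w\nmid\mathfrak rn$, the image of $\kappa^{\mathfrak r}_{n,k}(L)$ in $H^1(L_w,A)$ is unramified. It is zero unless $w$ lies above $\Sigma$.
- **(K3)** The class is transverse at the primes above $n$.
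- **(K4)** $\operatorname{loc}\kappa^{\mathfrak r}_{n\ell,k}(L)=\phi_\ell\operatorname{loc}\kappa^{\mathfrak r}_{n,k}(L)$ at the primes above $\ell\nmid n$.

We recall the reasons. Property (K1) is the norm relation. For (K2), the extension $K[\mathfrak rn]/K$ is unramified at $w$, so (2.1) applies; at primes not split in $K/F$, its local degree is at most $2$. For (K3), the reduction $\tilde P$ is divisible by $N\ell(N\ell+1)/2$. For (K4), reduce (2.2) modulo a prime above $\ell$. The class for $n\ell$ takes the value
$$\frac{a_\ell-(N\ell+1)\mathrm{Fr}_\ell}{\varpi^k}\tilde P$$
at $\sigma_\ell$. The class for $n$ takes the value $\frac{a_\ell\mathrm{Fr}_\ell-(N\ell+1)}{\varpi^k}\tilde P$ at $\mathrm{Fr}_\lambda$. These differ by $\mathrm{Fr}_\ell$.

### 2.3. Auxiliary split primes

**Lemma 2.1.** *For each $i\ge1$ there are a split prime $\mathfrak r_i\notin S$ and a surjection $\tau_i:\operatorname{Gal}(K[\mathfrak r_i]/K)\to\mathbb Z/p^i$ such that:*

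1. *$\tau_i(\mathrm{Fr}_v)=\pm1$ for $v\in\Sigma$, and $\tau_i(\mathrm{Fr}_v)=0$ for the other $v$ above $S$;*
2. *$a_{\mathfrak r_i}-2\in\mathcal O^\times$, and $H^*(K_v,\bar T)=0$ for $v\mid\mathfrak r_i$.*

*Proof.* Choose a $c$-stable finite set $S'$ of primes of $K$ that contains those above $S$ and generates the class group. Let $U$ be the group of $S'$-units. Let $\Sigma^+$ contain one prime from each conjugate pair in $\Sigma$, and put $b=\sum_{v\in\Sigma^+}\operatorname{ord}_v$.

Since $p$ is odd, $H^1(K(\mu_{p^i})/K,\mu_{p^i})=0$. So $U/U^{p^i}$ injects into $K(\mu_{p^i})^\times$ modulo $p^i$-th powers. Fix a generator $\zeta$ of $\mu_{p^i}$. Kummer theory gives $\sigma\in G_{K(\mu_{p^i})}$ with
$$\sigma(x^{1/p^i})=\zeta^{-b(x)}x^{1/p^i}\qquad(x\in U).$$
A high $p$-power of $g_0$ fixes $K(\mu_{p^i},U^{1/p^i})$ and acts as $-1$ on $\bar T$. Multiplying by it if necessary, we may assume that $\sigma$ has trace $\ne2$ on $\bar T$.

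Choose a prime $\mathfrak R\notin S'$, split over $F$, with Frobenius $\sigma$ on this Kummer extension and on $\bar T$. Let $\mathfrak r_i$ be the prime of $F$ below it. Frobenius has determinant $1$ and trace $\neq2$ on $\bar T$, so it has no eigenvalue $1$. This gives (2).

We have
$$\hat K^\times/K^\times=\Big(\prod_{v\in S'}K_v^\times\times\prod_{v\notin S'}\mathcal O_v^\times\Big)\Big/U.$$
The map $\psi(x)=b(x)+\log_\zeta\big(x_{\mathfrak R}^{(N\mathfrak R-1)/p^i}\bmod\mathfrak R\big)$ kills $U$. So $\tau_i=\psi-\psi\circ c$ is an idele class character. It kills $\hat F^\times$, has conductor $\mathfrak r_i$, is surjective on inertia at $\mathfrak R$, and satisfies (1). ∎

**Lemma 2.2.** *The class $\kappa_{n,k}$ lies in the Kummer image at every $v\nmid n$.*

*Proof.* By (K2) we may assume $v\in\Sigma$. Take $\mathfrak r=\mathfrak r_i$ with $i$ large in terms of $n$. For $m\mid n$, let $y'_m$ be the trace of $y_{\mathfrak rm}$ to $K[m]$. Above $v$, the extension $K[\mathfrak rm]/K[m]$ is unramified, with local degree divisible by a large power of $p$. Its local norms therefore kill $\Phi_v$. So all conjugates of $y'_m$ lie in $A^0$ at the primes above $v$.

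The class $\kappa^{\mathfrak r}_{n,k}(K[1])$ is given by (2.2) with $P=D_ny'_n$. Its local images in $H^1(\cdot,A)$ above $v$ are thus unramified cocycles with values in $A^0$. They vanish by (2.1). Now corestrict to $K$ and use (K1). ∎

## 3. A tame deformation

Put $\Lambda=\mathcal O[[X]]$, $\gamma=1+X$ and $R_k=\Lambda/(\varpi^k,\gamma^{p^k}-1)$. The rings $R_k$ are self-injective, and $\Lambda=\varprojlim R_k$.

Fix $\mathfrak r_i,\tau_i$ as in Lemma 2.1. Let $L_{i,k}$ be the extension of degree $p^k$ cut out by $\tau_i\bmod p^k$. For a finite $\Lambda$-module $Y$ and large $i$, let $T_i(Y)=T\otimes_{\mathcal O}Y$, where $g\in G_K$ acts by $g\otimes\gamma^{\tau_i(g)}$. Shapiro's lemma gives
$$H^1(K,T_i(R_k))=H^1(L_{i,k},A[\mathfrak p^k]).$$
All composition factors of $T_i(Y)$ are $\bar T$. So $T_i(Y)$ has no global invariants and no local cohomology above $\mathfrak r_i$.

Fix a nonprincipal ultrafilter on the indices $i$. "Almost all" refers to this ultrafilter, and $\prod^*$ denotes the ultraproduct. Ultraproducts are exact. An ultraproduct of finite modules of bounded order is isomorphic to almost all of its factors.

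### 3.1. Ultraprimes

An **ultraprime** is a sequence $\ell=(\ell_i)$ of Kolyvagin primes with $M(\ell_i)\to\infty$ along the ultrafilter, taken up to equality for almost all $i$. By §2.2 there is a free $\Lambda$-module $\mathcal V_\ell=\mathcal V^f_\ell\oplus\mathcal V^{tr}_\ell$, with summands of rank two, such that
$$\textstyle\prod^*H^1(K_{\lambda_i},T_i(Y))=\mathcal V_\ell\otimes Y$$
functorially in $Y$. The maps $\phi_{\ell_i}$ give a $\Lambda$-linear isomorphism $\phi_\ell:\mathcal V^f_\ell\to\mathcal V^{tr}_\ell$.

Let $\langle\,,\rangle$ be the sum of the Tate pairings at the primes of $L_{i,k}$ above $\ell_i$. Since $L_{i,k}/F$ is dihedral, the pairing
$$(x,y)=\sum_{g\in\operatorname{Gal}(L_{i,k}/K)}\langle g^{-1}x,cy\rangle\,g\in R_k$$
is symmetric, $R_k$-bilinear and perfect. In the limit we get a perfect symmetric form on $\mathcal V_\ell$ for which both summands are Lagrangian. Modulo $X$, the involution $c$ acts and preserves the form, and each summand has two eigenspaces of rank one.

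For a prime ideal $P\subset\Lambda$ with residue field $\mathsf k=\operatorname{Frac}(\Lambda/P)$, put
$$\mathbf H(P)=\mathsf k\otimes_\Lambda\varprojlim_k\textstyle\prod^*H^1(K,T_i(R_k/P)).$$
If $X\in P$, then $c$ acts on $\mathbf H(P)$.

**Lemma 3.1.** *Suppose we are given either*

1. *two linearly independent classes $x_1,x_2\in\mathbf H(P)$, where $X\notin P$; or*
2. *one nonzero $c$-eigenclass, or two of opposite signs, in $\mathbf H(P)$, where $X\in P$.*

*Then outside any given finite set there is an ultraprime $\ell$ at which these classes are unramified and have linearly independent localizations. Given also a nonzero $y\in\mathbf H(0)$, we can arrange that $\operatorname{loc}_\ell y\ne0$.*

*Proof.* Taking limits along the ultrafilter, the group $\mathcal G=\prod^*G_K$ acts on $T$ and has a surjection $\tau:\mathcal G\to\mathbb Z_p$. Let $\mathcal H$ be the common kernel. Put $\chi=\gamma^\tau$ and $V_\chi=T\otimes\mathsf k(\chi)$. This representation is absolutely irreducible. The element $(g_0^{p^i})_i$ is central in $\mathcal G/\mathcal H$ and acts as $-1$. So restriction embeds $\mathbf H(P)$ in $\operatorname{Hom}_{\mathcal G}(\mathcal H,V_\chi)$.

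Let $h=(h_i)\in\mathcal H$. For each $i$, take a finite Galois extension of $F$ containing $K[\mathfrak r_i]$ and $F(A[\mathfrak p^i])$, through which the $i$-th cocycles of the given classes factor at all levels $k\le i$. Choose a new prime $\ell_i$ with Frobenius $ch_i$ in this extension. Then $\ell=(\ell_i)$ is an ultraprime. The localization of a given class $x$ is its value at $(ch)^2$, namely
$$x[h]=x(h)+c\,x^c(h),\qquad x^c(h):=c\,x(chc).$$
Here $x^c\in\operatorname{Hom}_{\mathcal G}(\mathcal H,V_{\chi^{-1}})$.

In case (1), $V_\chi$ and $V_{\chi^{-1}}$ have different determinants. So the values of $(x_1,x_2,x_1^c,x_2^c)$ span $V_\chi^2\oplus V_{\chi^{-1}}^2$. The matrices $(x_1[h],x_2[h])$ therefore form an additive group that spans $M_2(\mathsf k)$. A quadratic form vanishing on an additive group vanishes on its span. Hence $q(h)=\det(x_1[h],x_2[h])$ is not identically zero.

In case (2), a class of sign $\epsilon$ has $x[h]=(1+\epsilon c)x(h)$. This is a nonzero homomorphism from $\mathcal H$ to the $\epsilon$-eigenline. Let $q$ be the product of the two such homomorphisms, or the square of the single one. Again $q\neq0$. In both cases, any $h$ with $q(h)\neq0$ gives the first assertion.

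The spanning argument of case (1) also gives $h_0$ with $y[h_0]\ne0$. Suppose $q$ vanishes wherever $y[h]\neq0$. If $y[h]=0$, the identity $q(hh_0)+q(hh_0^{-1})=2q(h)+2q(h_0)$ gives $q(h)=0$ as well. This contradicts $q\ne0$. ∎

**Remark 3.2.** Let $A'$ be a second variety with the same residual representation after extension of scalars. We may shrink $\mathcal H$ so that it also acts trivially on the Tate module of $A'$. The lemma then produces ultraprimes for $A$ and $A'$ simultaneously. Every ultraprime we construct comes from this lemma. So §§3–5 remain valid if only common ultraprimes are allowed.

### 3.2. The Selmer lattice

For $v\in\Sigma$, let $K_v'$ be the unramified $\mathbb Z_p$-extension of $K_v$. For the other $v$ above $S$, put $K'_v=K_v$. In both cases $\tau_i$ is trivial over $K_v'$. There is a functorial Kummer sequence
$$0\to A(K'_v)\otimes_{\mathfrak O}Y\to H^1(K'_v,T\otimes Y)\to\operatorname{Tor}_1^{\mathfrak O}(H^1(K'_v,A),Y)\to0,$$
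whose last term is left exact in $Y$.

Let $\mathcal N$ be a finite set of ultraprimes. Define $\mathrm{Sel}(Y)$ as the ultraproduct of the groups of classes in $H^1(K,T_i(Y))$ that

- are unramified outside $S$ and the primes $\ell_i$ with $\ell\in\mathcal N$, and
- restrict into $A(K'_v)\otimes Y$ at each $v$ above $S$.

This is a left exact functor of $Y$.

We always take $\mathcal N$ so large that no nonzero class in the finite group $H^1(G_{K,S},\bar T)$ is locally trivial on $\mathcal N$. This is possible by Lemma 3.1(2). By dévissage, $\mathrm{Sel}(Y)$ then embeds in $\mathcal V\otimes Y$, where $\mathcal V=\bigoplus_{\ell\in\mathcal N}\mathcal V_\ell$. For the same reason, the dual Selmer groups vanish in all our applications of (PT2). Put
$$\mathcal L=\varprojlim_k\mathrm{Sel}(R_k)\subset\mathcal V.$$

**Proposition 3.3.** *For every finite $Y$,*
$$\mathrm{Sel}(Y)=\{z\in\mathcal V\otimes Y:(z,\mathcal L)=0\}.$$
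*Moreover $\mathcal L=\mathcal L^\perp$. Hence $\mathcal V/\mathcal L$ is torsion-free, and $\mathcal L$ is free of rank $2|\mathcal N|$.*

*Proof.* Let $U_k\subset\mathrm{Sel}(R_k)$ be the subgroup cut out by the usual Kummer conditions over $L_{i,k}$ outside $\mathcal N$. It is stable under $c$, so (PT1) gives $U_k=U_k^\perp$.

The two sets of local conditions differ only above $\Sigma$. There a class in $\mathrm{Sel}(R_k)$ is allowed an unramified image in $H^1(L_w,A)$. By (2.1), such images are killed by a fixed power $\varpi^e$. So the projection $R_{k'}\to R_k$ maps $\mathrm{Sel}(R_{k'})$ into $U_k$ when $k'\ge k+e$. Hence $\mathcal L=\varprojlim U_k$. All these groups are finite, so for large $k'$ the images of $\mathcal L$ and $U_{k'}$ in $\mathcal V\otimes R_k$ agree.

Let $j:R_k\hookrightarrow R_{k'}$ be multiplication by $\varpi^{k'-k}(\gamma^{p^{k'}}-1)/(\gamma^{p^k}-1)$. On cohomology, $j$ is restriction followed by $A[\mathfrak p^k]\subset A[\mathfrak p^{k'}]$. For $z\in\mathcal V\otimes R_k$ and large $k'$, we claim that
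$$(z,\mathcal L)=0\iff jz\in U_{k'}^\perp=U_{k'}\iff z\in\mathrm{Sel}(R_k).$$
The first equivalence follows from the previous paragraph. In the second, $\Rightarrow$ is left exactness. For $\Leftarrow$, the completions of the fields $L_{i,k'}$ at $v\in\Sigma$ are the layers of $K_v'$, so unramified classes eventually die in them.

This proves the formula for $Y=R_k$. It follows for all $Y$, because both sides are left exact and $Y$ is the kernel of a map $R_k^a\to R_k^b$. Passing to the limit gives $\mathcal L^\perp=\mathcal L$. Finally, $\mathcal L\cong\operatorname{Hom}(\mathcal V/\mathcal L,\Lambda)$ is reflexive, hence free over the two-dimensional regular local ring $\Lambda$. ∎

Run the same construction with $\mathcal O$ in place of $\Lambda$, with $\tau_i=0$, and with $K'_v=K_v$ for all $v$. It gives a Lagrangian direct summand $\mathcal L^K\subset\mathcal V_0:=\mathcal V/X\mathcal V$. Its reduction modulo $\varpi^k$ is the classical Selmer group $U^K_k$ of $A[\mathfrak p^k]$ over $K$, relaxed at $\mathcal N$. The Tamagawa numbers enter through the comparison of the two lattices.

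**Proposition 3.4.** *Reduction modulo $X$ gives a map $\iota:\mathcal L/X\mathcal L\to\mathcal L^K$ with $\det\iota\doteq\varpi^{2t}$.*

*Proof.* Corestriction preserves Kummer conditions, so the image $\mathcal L_0$ of $\mathcal L$ lies in $\mathcal L^K$. By Proposition 3.3, the module $\mathcal L^K/(\mathcal L_0+\varpi^k\mathcal L^K)$ is dual to $\mathrm{Sel}(\mathcal O/\varpi^k)/U_k^K$. By (PT2) and (2.1), the latter is
$$\bigoplus_{v\in\Sigma}H^1(\mathbb F_v,\Phi_v)[\varpi^k].$$
For large $k$ it has length $2t$. So $\iota$ is a map between free modules of the same rank with cokernel of length $2t$. ∎

## 4. An integrality theorem

A **vertex** is a finite set $\nu$ of ultraprimes. We enlarge $\mathcal N$ to contain all vertices under discussion, and write $\nu\ell=\nu\cup\{\ell\}$. Put
$$\mathcal W_\nu=\bigoplus_{\ell\in\nu}\mathcal V_\ell^{tr}\oplus\bigoplus_{\ell\in\mathcal N\setminus\nu}\mathcal V^f_\ell,\qquad\mathcal S_\nu=\mathcal L\cap\mathcal W_\nu,\qquad\mathcal X_\nu=\mathcal V/(\mathcal L+\mathcal W_\nu).$$
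By Proposition 3.3, $\operatorname{Hom}(\mathcal X_\nu,Y)$ is the Selmer group with transverse conditions at $\nu$ and unramified conditions at $\mathcal N\setminus\nu$. So $\mathcal X_\nu$ and $\mathcal S_\nu=\operatorname{Hom}(\mathcal X_\nu,\Lambda)$ do not depend on $\mathcal N$.

Put $n_i=\prod_{\ell\in\nu}\ell_i$. By (K2) and (K3), the classes $\kappa^{\mathfrak r_i}_{n_i,k}(L_{i,k})$ define an element $\boldsymbol\kappa_\nu\in\mathcal S_\nu$. By (K4),
$$\operatorname{loc}_\ell\boldsymbol\kappa_{\nu\ell}=\phi_\ell\operatorname{loc}_\ell\boldsymbol\kappa_\nu.\tag{4.1}$$
We call $\nu\to\nu\ell$ a **step** if $\ell\notin\nu$ and $\operatorname{loc}_\ell\boldsymbol\kappa_\nu\neq0$. In that case $\boldsymbol\kappa_{\nu\ell}\ne0$.

Let $P$ be a prime of $\Lambda$ with residue field $\mathsf k$. Put $\mathcal L(P)=\mathcal L\otimes\mathsf k$ if $P$ has height at most one. For the maximal ideal $\mathfrak m$, put $\mathcal L(\mathfrak m)=\mathcal L^K/\varpi$. In each case $\mathcal L(P)$ is Lagrangian in $\mathcal V\otimes\mathsf k$. If $X\in P$, it equals $\mathcal L^K\otimes\mathsf k$ and is stable under $c$. Let
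$$\mathcal S_\nu(P)=\mathcal L(P)\cap(\mathcal W_\nu\otimes\mathsf k)\subset\mathbf H(P).$$
This is $\operatorname{Hom}(\mathcal X_\nu,\mathsf k)$ if $P\neq\mathfrak m$, and the classical Selmer group of $\bar T$, transverse at $\nu$, if $P=\mathfrak m$.

Elements of $\mathcal S_\nu(P)$ and $\mathcal S_{\nu\ell}(P)$ pair to zero, and only $\ell$ can contribute to their pairing. Hence
$$\operatorname{loc}_\ell\mathcal S_\nu(P)\ \perp\ \operatorname{loc}_\ell\mathcal S_{\nu\ell}(P).\tag{4.2}$$

**Lemma 4.1.** *Suppose $\boldsymbol\kappa_\nu\ne0$. Then $\mathcal X_\nu$ has rank one. For each $P$, finitely many steps lead from $\nu$ to a vertex $\nu'$ with $\dim\mathcal S_{\nu'}(P)\le1$.*

*Proof.* Suppose $d=\dim\mathcal S_\nu(P)\ge2$.

Assume first that $X\notin P$, or that both signs of $c$ occur in $\mathcal S_\nu(P)$. Lemma 3.1 gives a step $\nu\to\nu\ell$ such that $\mathcal S_\nu(P)$ surjects onto $\mathcal V^f_\ell\otimes\mathsf k$. By (4.2), $\operatorname{loc}_\ell\mathcal S_{\nu\ell}(P)=0$, so $\dim\mathcal S_{\nu\ell}(P)=d-2$. For $P=0$ this vanishing contradicts (4.1), which proves the first assertion.

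Otherwise $\mathcal S_\nu(P)$ has a single sign $\epsilon$. Choose a step with $\operatorname{loc}_\ell\mathcal S_\nu(P)\ne0$. By (4.2), the $\epsilon$-part of $\mathcal S_{\nu\ell}(P)$ has dimension $d-1$. The opposite part injects into a line. So either the dimension drops, or it stays the same and both signs now occur. The lemma follows by induction. ∎

The map $B_\nu:\mathcal L\to\mathcal V/\mathcal W_\nu$ is a square presentation of $\mathcal X_\nu$. Its adjugate gives an endomorphism, well defined up to a unit:
$$\beta_\nu:\ \mathcal V\to\mathcal V/\mathcal W_\nu\xrightarrow{\operatorname{adj}B_\nu}\mathcal L\subset\mathcal V.$$
For $\kappa\in\mathcal V$, write $\kappa\otimes\kappa$ for the endomorphism $z\mapsto(z,\kappa)\kappa$.

Suppose $\boldsymbol\kappa_\nu\ne0$. Then $B_\nu$ has corank one. Both $\beta_\nu$ and $\boldsymbol\kappa_\nu\otimes\boldsymbol\kappa_\nu$ are nonzero maps $\mathcal X_\nu\to\mathcal S_\nu$ between modules of rank one. Hence
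$$\boldsymbol\kappa_\nu\otimes\boldsymbol\kappa_\nu=u_\nu\,\beta_\nu\qquad\text{for some }u_\nu\in\operatorname{Frac}(\Lambda)^\times.\tag{4.3}$$
At a height one prime $P$, the module $\mathcal L_P$ is a direct summand of $\mathcal V_P$. The Smith normal form of $B_\nu$ then gives
$$\operatorname{ord}_Pu_\nu=2\operatorname{ord}_P\boldsymbol\kappa_\nu-\operatorname{length}(\mathcal X_{\nu,P})_{\rm tors}.\tag{4.4}$$

**Theorem 4.2.** *If $\boldsymbol\kappa_\nu\neq0$, then $u_\nu\in\Lambda$. For every step $\nu\to\nu\ell$, we have $u_{\nu\ell}\doteq u_\nu$.*

*Proof.* Consider a step, and localize everything at a height one prime $P$. Put $R=\Lambda_P$ and
$$\mathcal W'=\mathcal W_\nu+\mathcal W_{\nu\ell},\qquad\mathcal S'=\mathcal L\cap\mathcal W',\qquad Z=\mathcal V/(\mathcal L+\mathcal W').$$
The module $\operatorname{Hom}(Z,R)$ is the kernel of $\operatorname{loc}_\ell$ on $\mathcal S_\nu$, which is zero. So $Z$ is torsion. The exact sequence
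$$0\to\mathcal S'/\mathcal S_\nu\to\mathcal V_\ell^{tr}\to\mathcal X_\nu\to Z\to0$$
shows that $\mathcal S'/\mathcal S_\nu$ is free of rank one. Put
$$j=\operatorname{ord}\boldsymbol\kappa_\nu,\qquad a=\operatorname{ord}\operatorname{loc}_\ell\boldsymbol\kappa_\nu=\operatorname{ord}\operatorname{loc}_\ell\boldsymbol\kappa_{\nu\ell},\qquad d=\operatorname{length}\frac{\mathcal S'}{R\boldsymbol\kappa_\nu+R\boldsymbol\kappa_{\nu\ell}}.$$

The image of $\boldsymbol\kappa_{\nu\ell}$ in $\mathcal S'/\mathcal S_\nu$ has $\operatorname{ord}$ equal to $d-j$. So the image $C$ of $\mathcal V^{tr}_\ell$ in $\mathcal X_\nu$ has torsion of length $a-d+j$. Pairing with a generator of $\mathcal S_\nu$ identifies $\mathcal X_\nu/\mathrm{tors}$ with $R$, and maps $C$ onto the ideal of valuation $a-j$. Therefore
$$\operatorname{length}(\mathcal X_\nu)_{\rm tors}=(a-d+j)+\operatorname{length}Z-(a-j).$$
By (4.4), $\operatorname{ord}_Pu_\nu=d-\operatorname{length}Z$. The same calculation applies with $\nu$ and $\nu\ell$ interchanged. This proves $u_{\nu\ell}\doteq u_\nu$.

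Now fix $P$ and move to a vertex $\nu'$ as in Lemma 4.1. There $\mathcal X_{\nu',P}$ is free of rank one, so $\operatorname{ord}_Pu_\nu=\operatorname{ord}_Pu_{\nu'}\ge0$. Since $\Lambda$ is normal, $u_\nu\in\Lambda$. ∎

## 5. Proof of Theorem A

Define $B^K_\nu$, $\beta^K_\nu$ and $\mathcal X^K_\nu$ as above, using $\mathcal L^K\subset\mathcal V_0$. The classes $\kappa_{n_i,k}$ define $\kappa_\nu\in\ker B_\nu^K$. By (K1) and Lemma 2.1, $\boldsymbol\kappa_\nu$ reduces modulo $X$ to a unit multiple of $\kappa_\nu$.

Modulo $X$ we have $B_\nu=B^K_\nu\iota$, and so $\iota\operatorname{adj}B_\nu=\det(\iota)\operatorname{adj}B^K_\nu$. When $\boldsymbol\kappa_\nu\ne0$, Theorem 4.2 allows us to specialize (4.3). With Proposition 3.4 this gives the key identity
$$\boxed{\ \kappa_\nu\otimes\kappa_\nu\ \doteq\ u_\nu(0)\,\varpi^{2t}\,\beta^K_\nu,\qquad u_\nu(0)\in\mathcal O.\ }\tag{5.1}$$
If $\kappa_\nu\ne0$, it follows that $\mathcal X^K_\nu$ has rank one and
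$$2\operatorname{ord}\kappa_\nu=\operatorname{ord}u_\nu(0)+2t+\operatorname{length}(\mathcal X_\nu^K)_{\rm tors}.\tag{5.2}$$

For $\nu=\emptyset$, the class $\kappa_\nu$ is the Kummer class of $y_K$, and $\mathcal X^K_\nu$ is the dual of $\mathrm{Sel}_{\mathfrak p^\infty}(A/K)$. If $y_K$ has infinite order, the torsion of $\mathcal X_\emptyset^K$ is therefore dual to $\text{Ш}(A/K)[\mathfrak p^\infty]$. So (5.2) proves the second assertion of Theorem A.

For the first assertion we must pass from actual conductors to vertices. We use Kolyvagin's exchange argument (compare [Mc, Prop. 5.2]). Assume $m_\infty<\infty$ and put $k=m_\infty+1$. If $M(n)\ge k$, then $\kappa_{n,k}$ vanishes at level $k-1$. So it comes from a unique class $\bar\kappa_n\in H^1(K,\bar T)$. These classes are not all zero. They are Kummer outside $n$ by Lemma 2.2, are transverse at $n$, and satisfy (K4).

**Lemma 5.1.** *Suppose $\bar\kappa_n\ne0$ and $\ell\mid n$. There are Kolyvagin primes $\ell'\nmid n$, with $M(\ell')$ arbitrarily large, such that $\operatorname{loc}_{\ell'}\bar\kappa_n\ne0$ and $\bar\kappa_{n\ell'/\ell}\ne0$.*

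*Proof.* Choose a sign $\epsilon$ with $\bar\kappa_n^\epsilon\ne0$. Consider the classes that are Kummer outside $n$ and transverse at $n/\ell$. By (PT1), their image in $H^1(K_\lambda,\bar T)$ is a $c$-stable Lagrangian. So among them there is a nonzero class $z$ of sign $-\epsilon$.

By Lemma 3.1(2), choose $\ell'$ at which both $z$ and $\bar\kappa_n^\epsilon$ are locally nonzero. By (K4), $z$ and $\bar\kappa_{n\ell'}$ pair nontrivially at $\ell'$. They pair trivially away from $\ell\ell'$. Global reciprocity gives $\operatorname{loc}_\ell\bar\kappa_{n\ell'}\ne0$, and then (K4) gives $\bar\kappa_{n\ell'/\ell}\ne0$. ∎

Start from one $n$ with $\bar\kappa_n\neq0$ and replace its primes one at a time. For each $i$ we obtain $n_i$, with the same number of prime factors, such that $M(n_i)\ge i$ and $\bar\kappa_{n_i}\ne0$. These define a vertex $\nu$ with $\operatorname{ord}\kappa_\nu=m_\infty$. Now (5.2) gives $m_\infty\ge t$. **This proves Theorem A.** ∎

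**Corollary 5.2.**

1. *We have $m_\infty=t$ if and only if some vertex $\nu$ has $\boldsymbol\kappa_\nu\ne0$ and $u_\nu\in\Lambda^\times$.*
2. *If $\dim\mathrm{Sel}_{\mathfrak p}(A/K)=1$, then $m_0=m_\infty$.*

*Proof.* (1) If $m_\infty=t$, apply (5.2) to the vertex just constructed. Conversely, suppose $u_\nu$ is a unit. By Lemma 4.1 and Theorem 4.2 we may assume $\dim\mathcal S_\nu(\mathfrak m)\le1$. Then $\beta^K_\nu\not\equiv0\bmod\varpi$, and (5.1) gives $\operatorname{ord}\kappa_\nu=t$. So $m_\infty\le t$.

(2) We may assume $m_\infty<\infty$. Take $n$ with $\bar\kappa_n\ne0$ and as few prime factors as possible. By (K4), $\bar\kappa_n$ is locally zero at the primes dividing $n$, so it spans $\mathrm{Sel}_{\mathfrak p}(A/K)$. If $n\ne1$, apply Lemma 5.1. For the same reason, $\bar\kappa_{n\ell'/\ell}$ spans this group and is locally zero at $\ell'$. But $\bar\kappa_n$ is not locally zero at $\ell'$, a contradiction. Hence $n=1$ and $m_0=m_\infty$. ∎

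## 6. Invariance under congruences

From now on $F=\mathbb Q$, $p\ge5$, $p\nmid N$, and $\bar\rho=E[p]$ is surjective. Let $N_0$ be the Serre conductor of $\bar\rho$.

A **lift** is a weight two newform $g$ on $\Gamma_0(N_0Q)$, with $Q$ squarefree and prime to $pN_0$, together with a prime $\mathfrak p$ at which its residual representation is $\bar\rho$. The newform of $E$ is a lift, since for $p\ge5$ the conductor does not drop at additive primes. By level lowering [R2], there is a lift $f_0$ of level $N_0$.

For each lift, choose $A_g$ with multiplication by the maximal order, and a Hecke-equivariant map $J_0(N_0Q)\to A_g$ for which the induced map
$$\psi_g:T_pJ_0(N_0Q)\to A_g[\mathfrak p]$$
is nonzero. This can be arranged by an isogeny. If the primes dividing $N_0Q$ split in $K$, the usual Heegner points give $y_a\in A_g(K[a])$ for all $a$ prime to $N_0Q$.

Let $\xi$ be a quadratic or trivial Dirichlet character of conductor $d$ prime to $pN_0QD_K$. The points
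$$y_a^\xi=\xi(a)\sum_{\sigma\in\operatorname{Gal}(K[ad]/K[a])}\xi(\sigma)\,\sigma y_{ad}$$
form a Heegner system on the twist $A_g^\xi$. We denote it by $(g,K,\xi)$.

For $q\ne p$, the group $\Phi_q(\overline{\mathbb F}_q)$ is the quotient of $A_g^\xi[\mathfrak p^\infty]^{I_q}$ by its divisible part. It vanishes unless the conductor drops modulo $\mathfrak p$, that is, unless $q\mid Q$. For $q\mid Q$ it is nonzero and cyclic over $\mathcal O$, and Frobenius acts on it by $a_q(g)\xi(q)$. In particular, $t=0$ for $f_0$.

**Theorem 6.1.** *We have $m_\infty=t$ for $(g,K,\xi)$ if and only if $m_\infty=0$ for $(f_0,K,\xi)$.*

*Proof.* Use the same $S$, the same characters $\tau_i$, and common ultraprimes for the two systems (Remark 3.2). Reduce modulo the respective uniformizers and extend scalars to a common finite field $\mathbb F$. Bars denote the resulting objects over $\Omega=\mathbb F[[X]]$.

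The two modules $\bar{\mathcal V}$ are identified, and their pairings are proportional. Since $\mathcal V/\mathcal L$ is torsion-free, both $\bar{\mathcal L}_g$ and $\bar{\mathcal L}_0$ embed in $\bar{\mathcal V}$. Let $s$ be the number of $q\mid Q$ with $a_q(g)\xi(q)=1$.

*Step 1: the lattices.* Compare the local conditions for $Y=\Omega/X^j$. Above $p$, both are given by the flat cohomology of the finite flat model of $\bar\rho\otimes\xi$ over $\mathbb Z_p$. This model is unique by Raynaud's theorem. So the conditions agree there, and they also agree at the other primes of good reduction.

At $v\mid d$ the local cohomology vanishes. At $v\mid N_0Q$, the group $A^0(K'_v)$ is $p$-divisible, so $A(K_v')\otimes Y$ is computed from the component group. For $f_0$ it is zero. For $g$ it is zero except at the $2s$ primes with $a_q(g)\xi(q)=1$, where it is $Y$ with Frobenius acting by $\gamma^{\pm1}$.

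Restriction to $K'_v$ maps onto the Galois invariants, because $\mathbb Z_p$ has cohomological dimension one. So at each of these $2s$ primes, the condition for $g$ contains the condition for $f_0$ with quotient $Y[X]\cong\mathbb F$. By (PT2) and Proposition 3.3, $\bar{\mathcal L}_g\subset\bar{\mathcal L}_0$ with colength $2s$. Taking adjugates as in §5 gives
$$\bar\beta^{\,g}_\nu\doteq X^{2s}\bar\beta^{\,0}_\nu.\tag{6.1}$$

*Step 2: the classes.* For $e\mid Q$, let $\pi_e:X_0(N_0Q)\to X_0(N_0)$ be the map $z\mapsto ez$. Put
$$\psi'=\psi_{f_0}\circ\sum_{e\mid Q}\mu(e)a_e(g)\,\pi_{e*}.$$
By Ihara's lemma [R1, Thm. 4.1], the maps $\pi_{e*}$ are jointly surjective on Tate modules after localization at $\bar\rho$. So $\psi'\ne0$.

For a single prime $q\mid Q$, we have on differentials
$$U_q\pi_1^*=\pi_1^*T_q-\pi_q^*,\qquad U_q\pi_q^*=q\pi_1^*.$$
Also $a_q(f_0)\equiv(1+q)a_q(g)$ and $a_q(g)^2=1$. Hence $\psi'$ has $U_q$-eigenvalue $a_q(g)$. At all other primes the eigenvalues of $f_0$ and $g$ are congruent, since they are determined by $\bar\rho$.

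So $\psi'$ and $\psi_g$ factor through the quotient of $T_pJ_0(N_0Q)$ by the same maximal ideal of the full Hecke algebra. Since $p\nmid2N_0Q$ and $\bar\rho$ is irreducible, this quotient is two-dimensional [R2, Thm. 5.2]. By Schur's lemma, $\psi_g\doteq\psi'$.

The image under $\pi_q$ of a Heegner point is the conjugate of its image under $\pi_1$ by $\mathrm{Fr}_{\mathfrak q}$, for a fixed prime $\mathfrak q\mid q$. So the residual Kummer classes of the two systems differ, up to a constant, by the operator $\prod_{q\mid Q}(1-a_q(g)\xi(q)\mathrm{Fr}_{\mathfrak q})$. The same then holds for the derived classes. Since $\mathrm{Fr}_{\mathfrak q}$ acts as $\gamma^{\pm1}$,
$$\bar{\boldsymbol\kappa}^{\,g}_\nu\doteq X^s\,\bar{\boldsymbol\kappa}^{\,0}_\nu.\tag{6.2}$$

*Step 3: conclusion.* Suppose $u_\nu$ is a unit for one of the two systems. By Lemma 4.1 at $P=(\varpi)$ and Theorem 4.2, we may assume $\bar\beta_\nu\ne0$ for that system. Then $\bar{\boldsymbol\kappa}_\nu\ne0$ by (4.3). By (6.1) and (6.2), both are also nonzero for the other system. So both elements $u_\nu$ are defined, they lie in their respective rings $\Lambda$, and $\bar u^{\,g}_\nu\doteq\bar u^{\,0}_\nu$. Hence both are units. Now apply Corollary 5.2(1). ∎

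Taking $g$ to be the newform of $E$ and $\xi=1$ proves **Theorem C(1)**.

## 7. Changing the quadratic field

Let $K$ and $K_1$ be as in Theorem C(2), with discriminants $D,D_1$ and quadratic characters $\eta,\eta_1$. Put $\mathbf K=KK_1$ and $\Xi=\{1,\eta,\eta_1,\eta\eta_1\}$. We use four Heegner systems. Each involves two of the four quadratic twists over $\mathbb Q$:

| System | Twists |
|---|---|
| $(g,K,1)$ | $1,\ \eta$ |
| $(g,K,\eta_1)$ | $\eta_1,\ \eta\eta_1$ |
| $(g,K_1,1)$ | $1,\ \eta_1$ |
| $(g,K_1,\eta)$ | $\eta,\ \eta\eta_1$ |

**Lemma 7.1.** *The system $(E,K_1,\eta)$ has the same $m_\infty$ as the usual Heegner system of $E^\eta$ over $K_1$, for a parametrization with Manin constant prime to $p$.*

*Proof.* Put $d=|D|$, and let $\varphi$ parametrize $E$. Define
$$\varphi^\eta(z)=\sum_{b\bmod d}\eta(b)\varphi(z+b/d).$$
This is a map $X_0(Nd^2)\to E$ on which Galois acts through $\eta$. It is therefore a parametrization of $E^\eta$ over $\mathbb Q$. For the newform $f$ of $E$, we have $\sum_b\eta(b)f(z+b/d)=\sqrt D\,(f\otimes\eta)(z)$. Since $p\nmid D$, the Manin constant of $\varphi^\eta$ is prime to $p$.

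A Heegner point of conductor $a$ on $X_0(Nd^2)$ carries a cyclic isogeny of degree $d^2$. Let $\mathcal E$ be its middle curve, and write $(d)=\mathfrak d\bar{\mathfrak d}$ for the corresponding factorization in $K_1$. The points $z+b/d$ with $(b,d)=1$ correspond to the quotients $\mathcal E/C$, where $C$ is cyclic of order $d$ and complementary to both $\mathcal E[\mathfrak d]$ and $\mathcal E[\bar{\mathfrak d}]$. These are Heegner points of conductor $ad$ on $X_0(N)$.

The group $\operatorname{Gal}(K_1[ad]/K_1[a])=(\mathcal O_{K_1}/d)^\times/(\mathbb Z/d)^\times$ permutes them simply transitively. An element $(x_1,x_2)$ multiplies $b$ by $(x_1/x_2)^{\pm1}$, so it multiplies $\eta(b)$ by $\eta$ of its norm. Hence the image of our point under $\varphi^\eta$ is $\pm$ a conjugate of $y_a^\eta$ over $K_1$. Signs and conjugation do not affect $m_\infty$. ∎

**Lemma 7.2.** *There is a lift $g$, with all primes of its level split in $\mathbf K$, such that the numbers $d_\xi=\dim\mathrm{Sel}_{\mathfrak p}(A_g^\xi/\mathbb Q)$ add up to $1$ in each row of the table.*

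*Proof.* Call a prime $q\nmid pN$ *suitable* if it splits in $\mathbf K$ and $\bar\rho(\mathrm{Fr}_q)$ has eigenvalues $1$ and $2$. Then $H^1(\mathbb Q_q,\bar\rho)$ is a hyperbolic plane. One of its two isotropic lines is the unramified line.

Let $Q$ be a squarefree product of suitable primes. Define a self-dual Selmer group $\mathrm{Sel}_Q^\xi\subset H^1(\mathbb Q,\bar\rho\otimes\xi)$ by the flat condition at $p$, the ramified isotropic line at each $q\mid Q$, and unramified conditions elsewhere.

By level raising ([DT]; see [Z1, Thm. 2.1]), there is a lift $g$ of level $N_0Q$. It has $a_q(g)=1$ for $q\mid Q$, because $q\not\equiv-1\bmod p$. The component groups computed in §6 show that the Kummer conditions of $A_g^\xi$ are unramified outside $pQ$ and ramified at $Q$. Being self-dual, they are the conditions just listed. So $d_\xi=\dim\mathrm{Sel}^\xi_Q$.

By (PT1), adjoining a suitable prime $q$ to $Q$ lowers $d_\xi$ by one if $\operatorname{loc}_q\mathrm{Sel}_Q^\xi\ne0$, and raises it by one otherwise. For each $\xi$ with $d_\xi>0$, choose a nonzero $x_\xi\in\mathrm{Sel}^\xi_Q$. These classes are linearly independent in $H^1(\mathbf K,\bar\rho)$, since they lie in distinct eigenspaces.

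As $p\nmid DD_1$, we have $\bar\rho(G_{\mathbf K})=\mathrm{GL}_2(\mathbb F_p)$. So the $x_\xi$ jointly map $G_{\mathbf K(E[p])}$ onto a product of copies of $E[p]$. Hence some $\sigma\in G_{\mathbf K}$ has eigenvalues $1,2$ and satisfies $x_\xi(\sigma)\notin(\sigma-1)E[p]$ for all these $\xi$. A prime with Frobenius $\sigma$ lowers every positive $d_\xi$. Repeating, we reach $Q$ with all $d_\xi\le1$.

It remains to determine the parities. For two self-dual Selmer structures, [MR, Thm. 1.4] gives
$$\dim\mathrm{Sel}_{\mathcal F}-\dim\mathrm{Sel}_{\mathcal G}\equiv\sum_v\dim\mathcal F_v/(\mathcal F_v\cap\mathcal G_v)\pmod 2.$$
Our conditions differ from the Kummer conditions of $E^\xi$ only at primes dividing $NQ$, where $\xi$ is locally trivial. So the parity of $d_\xi-\dim\mathrm{Sel}_p(E^\xi/\mathbb Q)$ does not depend on $\xi$. By the $p$-parity theorem [DD], $(-1)^{\dim\mathrm{Sel}_p(E^\xi/\mathbb Q)}$ is the root number of $E^\xi$, which is $w(E)\xi(-1)$. Each row contains one even and one odd character, so its sum is $1$. ∎

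**Proof of Theorem C(2).** Take $g$ as in Lemma 7.2. All four systems have the same $t$, because every $\xi\in\Xi$ is locally trivial at the primes dividing $Q$. Each has a one-dimensional $\mathfrak p$-Selmer group over its quadratic field. So $m_0=m_\infty$ for each, by Corollary 5.2(2).

By hypothesis and Lemma 7.1, $m_\infty=t$ holds for $(E,K_1,1)$ and $(E,K_1,\eta)$. Theorem 6.1 transfers this equality to $f_0$ and then to $g$. Thus
$$m_0(g,K_1,1)=m_0(g,K_1,\eta)=t.\tag{7.1}$$

We use the explicit Gross–Zagier formula [CST, Thm. 1.1]. Let $K'$ be an imaginary quadratic field of discriminant $D'\neq-3,-4$ in which the primes of the level split. Let $\chi$ be a ring class character of conductor $f$ prime to the level. Then
$$L'(g/K',\chi,1)=\frac{8\pi^2(g,g)}{f\sqrt{|D'|}}\,\hat h(P_\chi),$$
where $P_\chi$ is the $g$-component of the $\chi$-weighted sum of Heegner points of conductor $f$, and $\hat h$ is the height over $K'$.

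Apply this to the four systems. The character $\eta_1$ has conductor $|D_1|$ over $K$, and $\eta$ has conductor $|D|$ over $K_1$. So for each of the two fields, the product of the two denominators is $|DD_1|$. For each field, the product of the two $L$-functions is $\prod_{\xi\in\Xi}L(g\otimes\xi,s)$. Therefore
$$\hat h(y_K)\,\hat h(y_K^{\eta_1})=\hat h(y_{K_1})\,\hat h(y_{K_1}^{\eta}).\tag{7.2}$$

Exactly two characters $\xi,\xi'\in\Xi$ have Selmer dimension one, and the other two twists have rank zero. Each of the two rank one groups $A_g^\xi(\mathbb Q)$ and $A_g^{\xi'}(\mathbb Q)$ contains one point from each side of (7.2). The point from the right side has infinite order by (7.1).

So the two points on the left are $\alpha$ and $\alpha'$ times the corresponding points on the right, with $\alpha,\alpha'$ in the coefficient field of $g$. By (7.2), $\alpha\alpha'=\pm1$. Together with (7.1), this gives
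$$m_0(g,K,1)+m_0(g,K,\eta_1)=2t.$$
By Theorem A, each summand is at least $t$. So both equal $t$, and $m_\infty=t$ holds for $(g,K,1)$. Theorem 6.1 transfers this to $f_0$ and then to $E$. ∎

**Proof of Theorem B.** Choose $K_1$ as in Theorem C(2). Since $p\nmid D_K$, both $E$ and $E^K$ have good ordinary reduction at $p$ and surjective mod $p$ representation. The prime $p$ and all primes dividing their conductors split in $K_1$. So the split case applies to both curves over $K_1$, and Theorem C(2) gives the conjecture for $(E,K)$. ∎
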